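\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\gn}{\mathfrak n}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}

\title{The Bernoulli property for horocycle skew products over hyperbolic base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which skew products $f(x,y)=(gx,h_{\varphi(x)}y)$ are Bernoulli. Here $g$ is a transitive Anosov diffeomorphism or a mixing subshift of finite type with a Gibbs measure, $\varphi$ is H\"older, and $h_t$ is the horocycle flow on a compact quotient of $PSL_2\R$. We prove that $f$ is Bernoulli if and only if $\varphi$ has mean zero and is not a coboundary. In particular, the $T,T^{-1}$ transformation of the horocycle map is Bernoulli, while none of its biased versions is. This is the reverse of what happens for the geodesic flow.
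\end{abstract}

\maketitle

\section{Introduction}

A measure preserving system is \emph{Bernoulli} if it is isomorphic to the shift on a sequence of independent, identically distributed random variables. For smooth volume preserving systems without zero Lyapunov exponents, this property already follows from weak mixing. When some exponents vanish it can fail even for K-systems, and skew products are the main setting in which the difference is studied.

Let $\Gamma<PSL_2\R$ be a cocompact lattice, let $N=PSL_2\R/\Gamma$ with its Haar probability measure $\nu$, and let $h_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$. We consider the map of $(M\times N,\mu\times\nu)$ given by
\begin{equation}\label{eq:f}
f(x,y)=(gx,\,h_{\varphi(x)}y).
\end{equation}
The base $g\colon M\to M$ is a topologically mixing subshift of finite type or a transitive Anosov diffeomorphism of a closed connected manifold. The measure $\mu$ is the equilibrium state of a H\"older potential, which includes the case of an invariant volume. The function $\varphi\colon M\to\R$ is H\"older. We call it a \emph{coboundary} if $\varphi=v\circ g-v$ almost everywhere for some measurable $v$.

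\begin{theorem}\label{thm:main}
The skew product \eqref{eq:f} is Bernoulli if and only if $\int\varphi\,d\mu=0$ and $\varphi$ is not a coboundary.
\end{theorem}

\subsection{Historical Background}

One can replace $h_t$ in \eqref{eq:f} by any measure preserving flow. Earlier results fall into three groups, according to the flow.

\begin{enumerate}[(a)]
\item For isometric flows, the skew product is Bernoulli as soon as it is weakly mixing \cite{RudIso}.

\item For the geodesic flow, the skew product is not Bernoulli if $\varphi$ has mean zero \cite{Kal,RudBM}. Over a volume preserving Anosov base it is Bernoulli if the mean is nonzero \cite{DKRH}; see also \cite{DQ}. Doucette \cite{Dou} extended the positive result to all smooth $PSL_2\R$ cocycles with a nonzero Lyapunov exponent over exponentially mixing bases.

\item For other flows of zero entropy, both answers occur. Katok \cite{Kat} obtained the first smooth non-Bernoulli K-systems by taking $\varphi>0$ and a flow that is not loosely Bernoulli, such as $h_t\times h_t$ \cite{Rat2}. Kanigowski, Rodriguez Hertz and Vinhage \cite{KRV} obtained such examples from certain Kochergin flows. In the positive direction, Burton and Shields \cite{BS} constructed a mixing $T$ whose $T,T^{-1}$ transformation is Bernoulli. For $\varphi$ of mean zero, Dong and Kanigowski \cite{DK} proved the Bernoulli property for a class of slowly growing flows that includes typical translation flows, and Nowak \cite{Now} proved it for some Kochergin flows.
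\end{enumerate}

The horocycle flow is covered by none of these results, and to our knowledge the problem was open both for zero and for nonzero mean. The cocycle $h_{\varphi(x)}$ has zero exponents, so \cite{Dou} does not apply. The flow is loosely Bernoulli \cite{Rat1}, so Katok's obstruction is absent. Its orbits also separate too quickly to be matched after a constant shift in time: a Bowen ball of length $\ell$ has volume of order $\ell^{-3}$, while the available shifts fill an interval of length of order $\ell$.

Theorem \ref{thm:main} contains the following two families as special cases.

\begin{cor}
\begin{enumerate}[(a)]
\item Let $T=h_1$, and give $\{-1,1\}^\Z$ the product measure under which $1$ has probability $p\in(0,1)$. The map $(x,y)\mapsto(\mathrm{shift}(x),T^{x_0}y)$ is Bernoulli if and only if $p=1/2$.
\item Let $g$ be a hyperbolic automorphism of $\R^2/\Z^2$ and let $a\in\R$. The real analytic volume preserving diffeomorphism $(x,y)\mapsto(gx,h_{a+\cos2\pi x_1}y)$ is Bernoulli if and only if $a=0$.
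\end{enumerate}
\end{cor}

In (b), the function $\cos 2\pi x_1$ is not a coboundary by Liv\v sic's theorem, since it does not vanish at the fixed point $0$. The maps in (b) have the K-property for every $a$ \cite{Kat}.

\subsection{Novelties in this work and future outlook}

We use the coupling method of Ornstein and Weiss \cite{OW}, and one step of our argument parallels the main idea of \cite{Dou}. There, the base and the fiber components of an unstable piece are analyzed separately. The fiber component is a horocycle arc. After a change of variables by the geodesic flow, one sees that this arc reaches very small cubes, whatever the base does. This closeness then absorbs the growth in the center direction.

The same separation is available for \eqref{eq:f}. When $\varphi$ has mean zero, an unstable piece spreads in time $\ell^2$ over a horocycle arc of length about $\ell$. Rescaling by the geodesic flow shows that \emph{any} two such arcs come within about $1/\ell$ of each other (Lemma \ref{lem:meet}). This distance is polynomially rather than exponentially small, and it is not enough to absorb the shear. Two further ingredients are needed.

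First, near their closest approach the two horocycles can be matched by a M\"obius time change $\psi$, as in Ratner's work \cite{Rat1}. To use this we must couple two copies $S,S'$ of the Birkhoff sums of $\varphi$ so that $S'_i\approx\psi(S_i)$, although $\psi$ changes the variance. We show that this is possible for most $i\le n$, provided that $|\psi'-1|$ is at most a small multiple of $1/\log n$ (Proposition \ref{prop:follow}). The dyadic construction is in the spirit of Koml\'os, Major and Tusn\'ady \cite{KMT}.

Second, this restriction lets us match only a proportion of order $1/\log n$ of the times at scale $n$. However, the unmatched times can be reused at scale $n/(\log n)^{8}$, as in the nesting arguments of \cite{ORW}. The total gain over all scales is comparable to $\sum 1/(i\log i)$, which diverges.

For nonzero mean, the drift forces $\psi'$ to be polynomially close to $1$, and a separation argument in the style of \cite{Rat2} rules out the Bernoulli property. That part holds over much more general bases (Theorem \ref{thm:drift}). We do not treat non-uniform lattices or smooth time changes of the horocycle flow, which seem to be the natural next cases.

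\subsection{Outline of Paper}

Section \ref{sec:base} collects the facts about the base, and Section \ref{sec:fiber} those about the fiber. Section \ref{sec:cost} defines the cost of a coupling and gives two ways to modify couplings. Section \ref{sec:follow} constructs the coupling that follows a time change. We prove the Bernoulli property for mean zero in Section \ref{sec:bern}. Section \ref{sec:drift} treats nonzero mean and completes the proof of Theorem \ref{thm:main}.

\section{The base dynamics}\label{sec:base}

In this section and in Sections \ref{sec:cost}--\ref{sec:bern}, we assume that $\varphi$ has mean zero and is not a coboundary. The letter $C$ denotes constants that may change from line to line.

\subsection{Reductions}

Using a Markov partition, we may assume that $g$ is a mixing subshift of finite type \cite{Bow}. Adding a coboundary $v\circ g-v$ to $\varphi$ changes $f$ by the isomorphism $(x,y)\mapsto(x,h_{v(x)}y)$. Multiplying $\varphi$ by a positive constant changes $f$ by a conjugacy with a diagonal matrix. By the standard theory \cite{PP,Lal}, we may therefore assume the following.
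\begin{itemize}
\item $\varphi(x)$ depends only on the coordinates $x_i$ with $i\le1$.
\item The asymptotic variance of $\varphi$ is $1$.
\item $\varphi$ takes values in a coset of a group $H$, where $H=\R$ or $H=b\Z$ with $b>0$, and $\varphi$ is not H\"older cohomologous to a function with values in a coset of a smaller closed subgroup.
\end{itemize}

From now on, $x$ denotes a \emph{past} $(x_i)_{i\le0}$. Let $P_x$ be the conditional law of the future $w=(w_1,w_2,\dots)$ given $x$, in its continuous version. Put $S_n=S_n(x,w)=\sum_{i<n}\varphi(g^i(xw))$. This depends only on $x$ and $w_1,\dots,w_n$. Given $w_1,\dots,w_n$, the remaining future has law $P_{xw_1\cdots w_n}$. Primed symbols always refer to a second copy.

Let $Z$ be a standard Gaussian variable, with density $\gn$. We use the following classical estimates. Part (a) is bounded distortion \cite{Bow}. Parts (b) and (c) are the Berry--Esseen theorem and the local limit theorem \cite{GH,HH,Lal}.

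\begin{theorem}\label{thm:base}
There are $C>0$ and $\theta\in(0,1)$ such that the following hold.
\begin{enumerate}[(a)]
\item If $x$ and $x'$ have the same last $k\ge1$ symbols, then $P_x$ and $P_{x'}$ are within $C\theta^k$ in total variation, and $|S_n(x,w)-S_n(x',w)|\le C\theta^k$ for all $n$ and $w$.
\item $|P_x(S_n\in I)-\mathbb P(\sqrt n\,Z\in I)|\le C/\sqrt n$ for all $x$, all $n$ and all intervals $I$.
\item Fix a word $v$ of length $k$ and a bounded interval $I$. If $H=\R$, then as $n\to\infty$, uniformly in $x$ and $t$,
\[
\sqrt n\,P_x\big(w_{n-k+1}\cdots w_n=v,\ S_n\in t+I\big)=\mu[v]\,|I|\,\gn(t/\sqrt n)+o(1).
\]
If $H=b\Z$, the same holds with the event $S_n=t$ and with $b$ in place of $|I|$, for $t$ in the coset of $H$ that contains the values of $S_n$.
\end{enumerate}
\end{theorem}

\subsection{Comparing Birkhoff sums}

A \emph{time change} is a continuous, piecewise $C^1$ map $\psi\colon\R\to\R$ whose \emph{distortion} $\sigma=\sup|\psi'-1|$ is at most $1/2$. We write $[t]_r=\lfloor t/r\rfloor$.

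\begin{lemma}\label{lem:cells}
Let $n\ge2$ and $1\le r\le\sqrt n$, and let $\psi$ be a time change with distortion $\sigma$. The following hold for all pasts $x,x'$ and all $t,t'\in\R$.
\begin{enumerate}[(a)]
\item The law of $[\psi(t+S_n)]_r$ under $P_x$ is within $C\log n/r$ in total variation of the law of $[\psi(t+\sqrt nZ)]_r$. Moreover, $P_x\big(\dist(\psi(t+S_n),r\Z)\le1\big)\le C\log n/r$.
\item The total variation distance between the law of $[\psi(t+S_n)]_r$ under $P_x$ and the law of $[t'+S_n]_r$ under $P_{x'}$ is at most
\[
C\Big(\sigma+\frac{|t'-\psi(t)|}{\sqrt n}+\frac{\log n}{r}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each value of $[\psi(t+S_n)]_r$ corresponds to an interval of values of $S_n$ of length at least $r/2$. At most $C\sqrt n\log n/r$ of these intervals meet $[-\sqrt n\log n,\sqrt n\log n]$. Apply Theorem \ref{thm:base}(b) to each of them and to the two remaining half-lines. This gives the first claim in (a). The second follows in the same way, since the preimage of the $1$-neighborhood of a point of $r\Z$ has length at most $4$.

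For (b), let $T(z)=(\psi(t+\sqrt nz)-\psi(t))/\sqrt n$, so that $|T'-1|\le\sigma$ and $|T(z)-z|\le\sigma|z|$. The distance between the laws of $T(Z)$ and $Z$ is
\[
\frac12\int|\gn(T(z))T'(z)-\gn(z)|\,dz\le C\sigma.
\]
The distance between the laws of $Z$ and $Z+a$ is at most $|a|$. Now use (a) for $\psi$ and for the identity.
\end{proof}

A \emph{coupling of length $n$} of $P_x$ and $P_{x'}$ is a joint law of two words $w,w'$ of length $n$ with these marginals. Two discrete random variables $\xi,\xi'$ are \emph{maximally coupled} if, for every $v$, the probability that $\xi=\xi'=v$ is the minimum of the probabilities that $\xi=v$ and that $\xi'=v$. In this case the probability that $\xi\ne\xi'$ is the total variation distance between their laws.

\begin{lemma}\label{lem:shift}
For all $\e,\eta\in(0,1)$ there is $\delta>0$ such that the following holds for all large $n$. For all pasts $x,x'$ and all $u\in H$ with $|u|\le\delta\sqrt n$, there is a coupling of length $n$ under which, with probability at least $1-\eta$,
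\[
w_i=w_i'\quad\text{and}\quad|u+S_i'-S_i|\le\e\qquad\text{for all }\eta n\le i\le n.
\]
\end{lemma}

\begin{proof}
Choose $k$ with $C\theta^k\le\min(\e,\eta)/2$, and let $n_1=\lfloor\eta n\rfloor$. Let $\xi$ consist of the last $k$ symbols of $w_1\cdots w_{n_1}$ together with $[S_{n_1}]_{\e/2}$. Define $\xi'$ in the same way from $w'$ and $u+S'_{n_1}$.

Sum Theorem \ref{thm:base}(c) over the values in a range of order $\sqrt{n_1}$, and use Theorem \ref{thm:base}(b) for the tails. This shows that the laws of $\xi$ and $\xi'$ are within $C|u|/\sqrt{n_1}+o(1)$ of each other, which is at most $\eta/2$ if $\delta$ is small and $n$ is large. Couple the first $n_1$ symbols so that $\xi,\xi'$ are maximally coupled. On the event $\xi=\xi'$, use Theorem \ref{thm:base}(a) to make all later symbols agree with conditional probability at least $1-\eta/2$.
\end{proof}

\section{Geometry of the Fiber $N$}\label{sec:fiber}

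Nothing in this section involves the base. We give $N$ the distance $d$ induced by a right-invariant Riemannian metric, scaled so that $d(h_ty,y)\le|t|$. For any group element $q$, the distance $d(qy,y)$ is at most the distance from $q$ to the identity. Let $h_c^-=\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$.

The next lemma plays the role of the fiberwise equidistribution in \cite{Dou}.

\begin{lemma}\label{lem:meet}
There is $C_1\ge1$ such that for all $y,y'\in N$ and all $\ell\ge1$ there are $t_*,t_*',c\in\R$ with
\[
h_{t'_*}y'=h^-_c\,h_{t_*}y,\qquad |t_*|,|t_*'|\le C_1\ell,\qquad C_1^{-1}\le|c|\ell\le C_1.
\]
\end{lemma}

\begin{proof}
First let $\ell=1$. The map $(t,c,t')\mapsto h_{-t'}h_c^-h_t$ is a homeomorphism from $\R\times(\R\setminus\{0\})\times\R$ onto the open set $U\subset SL_2\R$ of matrices that are not upper triangular. For given $y,y'$, the matrices $q$ with $y'=qy$ form a coset of a lattice. A lattice is not contained in the upper triangular group, so this coset meets $U$. Hence the open sets $\{(y,qy):y\in N,\ q\in V\}$, with $V$ open and relatively compact in $U$, cover $N\times N$. A finite subcover gives $C_1$.

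For general $\ell$, let $a=\operatorname{diag}(\ell^{1/2},\ell^{-1/2})$ and apply the case $\ell=1$ to $a^{-1}y$ and $a^{-1}y'$. Then use $ah_ta^{-1}=h_{\ell t}$ and $ah^-_ca^{-1}=h^-_{c/\ell}$.
\end{proof}

Near such an encounter, the two horocycles stay close after a M\"obius change of parameter. Indeed, if $cs<1$ and $s'=s/(1-cs)$, then computing $h_{s'}h_c^-h_{-s}$ gives
\begin{equation}\label{eq:mobius}
h_{t_*'+s'}\,y'=\begin{pmatrix}(1-cs)^{-1}&0\\c&1-cs\end{pmatrix}h_{t_*+s}\,y.
\end{equation}

We will also use the following consequence of cocompactness. The lattice $\Gamma$ has no parabolic elements, and it has only finitely many conjugacy classes with trace in any bounded set. So there is $\gamma_0\in(0,1)$ such that
\begin{equation}\label{eq:trace}
\text{if $q\in SL_2\R$ fixes a point of $N$ and $|\tr q-2|<\gamma_0$, then $q=\mathrm{id}$.}
\end{equation}

\section{The cost of a coupling}\label{sec:cost}

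A \emph{state} is a pair $(x,y)$ consisting of a past and a point of $N$. After $i$ steps, its fiber coordinate is $y_i=h_{S_i}y$. Given two states and a coupling $\pi$ of length $n$, put
\[
\mathfrak d_i=\begin{cases}1,&w_i\ne w_i',\\ \min\{1,d(y_i,y_i')\},&w_i=w_i',\end{cases}
\qquad\qquad
\cost(\pi)=\mathbb E_\pi\,\frac1n\sum_{i=1}^n\mathfrak d_i.
\]Let $D_n$ be the supremum, over all pairs of states, of the least cost of a coupling of length $n$. Couplings can be concatenated, by choosing the second one according to the states reached by the first. Therefore $nD_n$ is subadditive, and
\[
D:=\lim_{n\to\infty}D_n=\inf_nD_n
\]
exists. Our goal is to show that $D=0$.

The next two lemmas let us prescribe how the endpoints of the two orbits are coupled. In both, the states are fixed, $\xi$ is a function of $w$, and $\xi'$ is a function of $w'$.

\begin{lemma}[Repair]\label{lem:repair}
For any coupling $\pi$, there is a coupling of the same length under which $\xi,\xi'$ are maximally coupled and whose cost is at most $\cost(\pi)+\pi(\xi\ne\xi')$.
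\end{lemma}

\begin{proof}
Keep the restriction of $\pi$ to $\{\xi=\xi'\}$. This removes the same measure from the law of $\xi$ and from the law of $\xi'$. The two remaining marginals have mass $\pi(\xi\ne\xi')$. Couple them so that $\xi,\xi'$ are maximally coupled. Since $\mathfrak d_i\le1$, the bound on the cost follows.
\end{proof}

\begin{lemma}[Filling]\label{lem:fill}
Let $L\ge2n$, and suppose that $\xi$ and $\xi'$ are functions of words of length $L$, each taking at most $L^2$ values. There is a coupling of length $L$ under which $\xi,\xi'$ are maximally coupled and whose cost is at most $D_n+C\sqrt{n\log L/L}$.
\end{lemma}

\begin{proof}
Sample $(\xi,\xi')=(v,v')$ from a maximal coupling. It remains to couple $Q=P_x(\,\cdot\mid\xi=v)$ with $Q'=P_{x'}(\,\cdot\mid\xi'=v')$. Cut time into $p=\lfloor L/n\rfloor$ blocks of length $n$ and a remainder.

Let $\delta_k$ be the total variation distance between the laws of the $k$th block under $Q$ and under $P_x$, both conditioned on the preceding blocks. Define $\delta_k'$ likewise. We couple the blocks one after another. By modifying an optimal coupling for the current states, we can couple the $k$th blocks at cost at most $D_n+\delta_k+\delta_k'$. Pinsker's inequality and the chain rule for relative entropy give
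\[
2\sum_{k=1}^p\mathbb E_Q\,\delta_k^2\le-\log P_x(\xi=v).
\]
The average of the right side over $v$ is at most $\log L^2$. So the average of $\delta_k$ over $k$, $v$ and $Q$ is at most $\sqrt{\log L/p}$, and the same holds for $\delta_k'$. The remainder adds at most $n/L$ to the cost.
\end{proof}

\section{Following a time change}\label{sec:follow}

In this section we assume $D>0$ and set $\e=D/10$.

For fixed $y,y'\in N$, a \emph{configuration} $(x,t,x',t')$ stands for the pair of states $(x,h_ty)$ and $(x',h_{t'}y')$. We write $X_i=t+S_i$ and $X_i'=t'+S_i'$. The coset $X_i'-X_i+H$ does not depend on $i$.

Suppose we are given a time change $\psi$, an integer $n_0$ and a configuration. We call $s\in\R$ \emph{good} if
\begin{enumerate}[(G1)]
\item $d(h_{\psi(s_1)}y',h_{s_1}y)\le\e$ whenever $|s_1-s|\le n_0\|\varphi\|_\infty$, and
\item $\dist\big(\psi(s)-s-(t'-t),H\big)\le\e$.
\end{enumerate}
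Condition (G2) is automatic when $H=\R$. It depends on the configuration only through the coset $t'-t+H$.

\begin{prop}\label{prop:follow}
For every $\eta\in(0,1)$ there are $\sigma_0>0$ and $n_0=2^{j_0}$ such that the following holds for all large $j$. Let $y,y'\in N$, let $\psi$ have distortion $\sigma\le\sigma_0/j$, and let $(x,t,x',t')$ be a configuration with $|t'-\psi(t)|\le\sigma_02^{j/2}$. Let $\rho$ be the average of $P_x(X_{kn_0}\text{ is good})$ over $0\le k<2^{j-j_0}$. Then there is a coupling of length $2^j$ with cost at most
\[
D-\tfrac12D\rho+\eta,
\]
under which $|X'_{2^j}-\psi(X_{2^j})|\le2^{j/4}$ with probability at least $1-\eta$.
\end{prop}

\begin{proof}
We consider all configurations with $t'-t$ in the given coset of $H$. We call $u=t'-\psi(t)$ the \emph{mismatch} of a configuration. Put $r_i=2^{\lfloor i/4\rfloor}$. For couplings of length $2^i$, the \emph{end cells} are
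\[
[\psi(X_{2^i})]_{r_i}\qquad\text{and}\qquad[X'_{2^i}]_{r_i}.
\]
By Lemma \ref{lem:cells}(b), there is a constant $C_0$ such that the distance between their laws is at most
\[
p_i(u):=C_0\big(\sigma+|u|2^{-i/2}+2^{-i/5}\big).
\]

Let $\delta$ be given by Lemma \ref{lem:shift} for $\e$ and $\eta/10$. Set $B=\max\{10C_0,2/\delta\}$ and $\sigma_0=\eta/(8B)$. Take $j_0$ large enough for Step 1 below and so that $B\sum_{i\ge j_0}2^{-i/5}\le\eta/4$. Then take $j$ so large that $\sigma n_0\|\varphi\|_\infty\le\e$.

Let $\kappa(s)=D/2$ if $s$ is good, and $\kappa(s)=D$ otherwise. Let $K_i(x,t)$ be the average of $\mathbb E\,\kappa(X_{kn_0})$ over $0\le k<2^{i-j_0}$. This quantity involves only the first marginal of a coupling. Define $\eta_{j_0}=\eta/2$ and $\eta_{i+1}=\eta_i+B(\sigma+2^{-i/5})$.

We prove the following claim by induction on $i\in[j_0,j]$. \emph{Every configuration has a coupling of length $2^i$ whose end cells are maximally coupled and whose cost is at most}
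\begin{equation}\label{eq:claim}
K_i(x,t)+\eta_i+B|u|2^{-i/2}.
\end{equation}

\textit{Step 1: the case $i=j_0$.} Here $K_{j_0}(x,t)=\kappa(t)$. If $|u|>\frac\delta2\sqrt{n_0}$, then \eqref{eq:claim} exceeds $1$, and any coupling with maximally coupled end cells will do. If $t$ is not good, fix $n$ with $D_n\le D+\eta/4$ and apply Lemma \ref{lem:fill}. For large $j_0$, this gives cost at most $D+\eta/2$.

Now suppose that $t$ is good and $|u|\le\frac\delta2\sqrt{n_0}$. By (G2), there is $u_0\in H$ with $|u-u_0|\le\e$. Use Lemma \ref{lem:shift} with $u_0$. With probability at least $1-\eta/10$, for all $k$ with $\eta n_0/10\le k\le n_0$ we have $w_k=w_k'$ and
\[
|X_k'-\psi(X_k)|\le|u-u_0|+|u_0+S_k'-S_k|+\sigma|S_k|\le3\e.
\]
At these times, (G1) gives $\mathfrak d_k\le4\e\le D/2$. So the cost is at most $D/2+\eta/5$. On the same event the end cells agree, unless $\psi(X_{n_0})$ is within $1$ of $r_{j_0}\Z$. By Lemma \ref{lem:cells}(a), they therefore differ with probability at most $\eta/5$ when $j_0$ is large. Lemma \ref{lem:repair} now gives the claim.

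\textit{Step 2: from $i$ to $i+1$.} Use the coupling of length $2^i$ for the given configuration, followed by the coupling of length $2^i$ for the configuration that it reaches.

The end cells of the first half agree outside an event of probability at most $p_i(u)$. When they agree, the second half starts with mismatch at most $r_i$ in absolute value. Its end cells then agree outside an event of conditional probability at most $p_i(r_i)$. Since $r_i$ divides $r_{i+1}$, the end cells for length $2^{i+1}$ differ with probability at most $p_i(u)+p_i(r_i)$.

The quantity $K_{i+1}(x,t)$ is the mean of $K_i(x,t)$ and the expected value of $K_i$ at time $2^i$. So the concatenation has cost at most
\[
K_{i+1}(x,t)+\eta_i+\tfrac12B|u|2^{-i/2}+\tfrac12Br_i2^{-i/2}+\tfrac12p_i(u).
\]
Apply Lemma \ref{lem:repair}, which adds at most $p_i(u)+p_i(r_i)$. Since $r_i2^{-i/2}\le2^{-i/5}$ and $B\ge10C_0$, the resulting cost is at most
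\[
K_{i+1}(x,t)+\eta_i+B(\sigma+2^{-i/5})+\big(\tfrac12B+\tfrac32C_0\big)|u|2^{-i/2}.
\]
As $\frac12B+\frac32C_0\le B/\sqrt2$, this proves \eqref{eq:claim} for $i+1$.

\textit{Step 3: conclusion.} For $i=j$ and the given configuration, we have $K_j(x,t)=D-\frac12D\rho$ and
\[
\eta_j+B|u|2^{-j/2}\le\eta/2+Bj\sigma+\eta/4+B\sigma_0\le\eta.
\]
Finally, $p_j(u)\le\eta$ for large $j$, and $r_j\le2^{j/4}$.
\end{proof}

\section{The Bernoulli property for mean zero}\label{sec:bern}

\subsection{Very Weakly Bernoulli Partitions}

For two laws on words of length $n$, let $\bar d_n$ be the least expected proportion of disagreeing letters over all couplings. A finite partition $\mathcal Q$ is \emph{very weakly Bernoulli} if the expected $\bar d_n$ distance between the law of the $\mathcal Q$-name at times $1,\dots,n$ and its conditional law given the name at times $\le0$ tends to $0$.

We use the following form of Ornstein's theorems \cite[Theorems A and B]{OW}. If an automorphism has an increasing sequence of very weakly Bernoulli partitions whose iterates together generate the $\sigma$-algebra, then it is Bernoulli.

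\begin{lemma}\label{lem:vwb}
If $D=0$, then $f$ is Bernoulli.
\end{lemma}

\begin{proof}
Let $\beta$ be a finite partition of $N$ whose boundaries are $\nu$-null. Let $V_\delta$ be the $\delta$-neighborhood of these boundaries, for $\delta<1$. Let $\mathcal Q$ be the partition according to the symbol $x_0$ and the atom of $\beta$ containing $y$. The state $z=(x,y)$ determines the $\mathcal Q$-name at times $\le0$, and given $z$ the future has law $P_x$.

Let $\lambda_z$ be the conditional law, given $z$, of the name at times $1,\dots,n$. Two names agree at time $i$ unless $\mathfrak d_i\ge\delta$ or $y_i\in V_\delta$. Hence
\[
\bar d_n(\lambda_z,\lambda_{z'})\le\frac{D_n}\delta+\frac1n\sum_{i=1}^nP_x(y_i\in V_\delta).
\]
Integrate over independent $z$ and $z'$. By the convexity of $\bar d_n$, the expected distance in the definition is at most $D_n/\delta+\nu(V_\delta)$. Letting $n\to\infty$ and then $\delta\to0$ shows that $\mathcal Q$ is very weakly Bernoulli. Now let $\beta$ run through an increasing sequence of such partitions with diameters tending to $0$.
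\end{proof}

\subsection{The gain at one scale}

\begin{prop}\label{prop:gain}
Suppose that $D>0$. There are $a_*>0$ and $C>0$ such that the following holds for all large $n$. With $j=\lceil\log_2n\rceil$, there is $n'$ with $2n\le n'\le Cj^8n$ and
\[
D_{n'}\le D_n+j^{-2}-a_*/j.
\]
\end{prop}

\begin{proof}
We keep $\e=D/10$. Step 1 will produce a constant $\rho_0\in(0,1)$ that depends only on $\e$ and $H$. Put $\eta=D\rho_0/20$, and let $\sigma_0$ and $n_0$ be given by Proposition \ref{prop:follow}. Fix an integer $A\ge14C_1/\sigma_0$. Let $m$ be the least power of $2$ with $m\ge nj^6$, and set
\[
R=A^2j^2,\qquad \ell=\sqrt{Rm},\qquad r=m^{1/4},\qquad n'=3Rm,\qquad \bar D=D_n+j^{-2}.
\]
Note that $\bar D\ge D$. All estimates below are for large $n$, and are uniform in the states. For each of the lengths $m$, $2m$ and $Rm$, Lemma \ref{lem:fill} gives cost at most $D_n+Cj^{-5/2}\le\bar D$.

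Fix two states $(x,y)$ and $(x',y')$. We must construct a coupling of length $n'$ with cost at most $\bar D-a_*/j$. Take $t_*,t_*',c$ from Lemma \ref{lem:meet}, and put $\Delta=t_*'-t_*$. Define
\[
\psi(t_*+s)=t_*'+\frac s{1-cs}\qquad\text{for }|s|\le3\sqrt m,
\]
and extend $\psi$ continuously with slope $1$ outside this interval. There we have $|cs|\le3C_1/(Aj)$, so $\psi$ is a time change with distortion
\[
\sigma\le\frac{7C_1}{Aj}\le\frac{\sigma_0}{\log_2m}.
\]
Call a configuration with positions $t,t'$ \emph{aligned} if
\[
|t-t_*|\le\sqrt m\qquad\text{and}\qquad|t'-t-\Delta|\le m^{1/3}.
\]
Its mismatch $u$ then satisfies $|u|\le m^{1/3}+\sigma\sqrt m=o(\sqrt m)$. So Proposition \ref{prop:follow} applies to it, with length $m$.

\textit{Step 1: for an aligned configuration, $\rho\ge\rho_0$.} Let $J=t_*+[\sqrt m,2\sqrt m]$. By \eqref{eq:mobius}, every point of $J$ satisfies (G1). For $m/2\le i\le m$ and any interval $I\subset J$, Theorem \ref{thm:base}(b) gives
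\begin{equation}\label{eq:lower}
P(X_i\in I)\ge\frac{a_0|I|-C}{\sqrt m},\qquad a_0=\gn(5).
\end{equation}
If $H=\R$, it follows that $X_i$ is good with probability at least $a_0/2$.

Suppose that $H=b\Z$. Put $\e_1=\min\{\e,b/3\}$ and $\tau=|c|\sqrt m$. The two-sided bound on $c$ gives $\tau\to0$ and $\tau\sqrt m\to\infty$. On $J$, the function $\psi(s)-s$ is monotone, and the absolute value of its derivative lies in $[\tau,5\tau]$. So $J$ contains at least $\tau\sqrt m/(2b)$ disjoint intervals, each of length at least $2\e_1/(5\tau)$, on which (G2) holds. These lengths tend to infinity. By \eqref{eq:lower}, $X_i$ is good with probability at least $a_0\e_1/(10b)$.

Half of the times $kn_0<m$ lie in $[m/2,m]$. So we may take $\rho_0=a_0/4$ in the first case and $\rho_0=a_0\e_1/(20b)$ in the second.

\textit{Step 2: blocks of length $2m$.} For every configuration we choose a coupling of length $2m$ under which $[S_{2m}]_r$ and $[S'_{2m}]_r$ are maximally coupled. By Lemma \ref{lem:cells}(b), any such coupling satisfies
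\begin{equation}\label{eq:hold}
\mathbb P\big(|S'_{2m}-S_{2m}|>r\big)\le Cm^{-1/5}.
\end{equation}
If the configuration is not aligned, we use Lemma \ref{lem:fill}, and the cost is at most $\bar D$. We now show that for an aligned configuration we can achieve cost at most $\bar D-D\rho_0/8$.

For the first $m$ steps, use Proposition \ref{prop:follow}. The cost is at most $\bar D-D\rho_0/2+\eta$. With probability at least $1-\eta$,
\[
|S_m'-S_m|\le r+|u|+\sigma|S_m|.
\]
The right side, divided by $\sqrt m$, tends to $0$ in probability. For the next $m$ steps, apply Lemma \ref{lem:fill} to $[S_{2m}]_r$ and $[S'_{2m}]_r$, conditionally on the first half. This costs at most $\bar D$. By Lemma \ref{lem:cells}(b), applied conditionally, these two variables differ with total probability at most $\eta+o(1)\le2\eta$. After applying Lemma \ref{lem:repair}, the cost of the whole block is at most
\[
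\bar D-\tfrac14D\rho_0+\tfrac12\eta+2\eta=\bar D-\tfrac18D\rho_0.
\]

\textit{Step 3: the coupling of length $n'$.} Start from $t=t'=0$. For the first $\ell^2=Rm$ steps, apply Lemma \ref{lem:fill} to $[S_{\ell^2}+\Delta]_r$ and $[S'_{\ell^2}]_r$. Let $E$ be the event that these agree and $|S_{\ell^2}|\le\ell$. Since the two variables are maximally coupled and $|\Delta|\le2C_1\ell$, Lemma \ref{lem:cells}(a) gives
\[
\mathbb P(E)\ge\int_{-1}^1\min\{\gn(z),\gn(z+\Delta/\ell)\}\,dz-o(1)\ge a_1,
\]
where $a_1>0$ depends only on $C_1$. Follow this by $R$ blocks of length $2m$, each coupled as in Step 2 according to the configuration at its start.

Let $R/2\le k<R$, and let $t_k=\ell^2+2mk$ be the starting time of the $k$th block. The event $E$ is determined at time $\ell^2$. Given the first $\ell^2$ steps of both words, the rest of $w$ has its usual conditional law. On $E$ we have $|X_{\ell^2}-t_*|\le(C_1+1)\ell$, and $\ell^2\le2mk\le2\ell^2$. So Theorem \ref{thm:base}(b) gives
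\[
\mathbb P\big(E\text{ and }|X_{t_k}-t_*|\le\sqrt m\big)\ge a_2\frac{\sqrt m}\ell=\frac{a_2}{Aj},
\]
with $a_2>0$ independent of $n$. By \eqref{eq:hold}, outside an event of probability $CRm^{-1/5}$, no block changes $X'-X$ by more than $r$. In that case, on $E$,
\[
|X'_{t_k}-X_{t_k}-\Delta|\le(R+1)r\le m^{1/3}.
\]
Hence the $k$th block starts from an aligned configuration with probability at least $a_2/(2Aj)$.

The blocks with $R/2\le k<R$ cover at least a quarter of the $n'$ steps. Every part of the coupling has conditional cost at most $\bar D$, and each aligned block saves $D\rho_0/8$. So the total cost is at most $\bar D-a_*/j$, with $a_*=a_2D\rho_0/(64A)$.
\end{proof}

\subsection{Summing over the scales}

\begin{theorem}\label{thm:zero}
If $\varphi$ has mean zero and is not a coboundary, then $f$ is Bernoulli.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:vwb}, it suffices to show that $D=0$. Suppose that $D>0$. Starting from a large $n_1$, define $n_{i+1}=n_i'$ by Proposition \ref{prop:gain}, and let $j_i=\lceil\log_2n_i\rceil$. Then
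\[
j_i+1\le j_{i+1}\le j_i+C\log j_i.
\]
The first inequality gives $\sum j_i^{-2}<\infty$. By the second, for large $k$ the interval $[2^k,2^{k+1})$ contains at least $2^k/(Ck)$ of the numbers $j_i$. Therefore $\sum1/j_i=\infty$. Summing the inequalities
\[
D_{n_{i+1}}-D_{n_i}\le j_i^{-2}-a_*/j_i
\]
gives $D_{n_i}\to-\infty$, which is impossible.
\end{proof}

\section{Nonzero mean and the proof of Theorem \ref{thm:main}}\label{sec:drift}

This section uses no hyperbolicity. We let $g$ be any ergodic automorphism of a standard probability space $(M,\mu)$, and $x$ again denotes a point of $M$. We write $S_n(x)=\sum_{i<n}\varphi(g^ix)$ and $y_i=h_{S_i(x)}y$.

\begin{theorem}\label{thm:drift}
Let $\varphi$ be bounded and measurable, with mean $\bar\varphi\ne0$. Suppose that $S_n(x)-n\bar\varphi=O(n^{2/3})$ for almost every $x$. Then the skew product \eqref{eq:f} is not Bernoulli.
\end{theorem}

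We first record what the Bernoulli property would imply. This is the well-known extremality of Bernoulli systems.

\begin{lemma}\label{lem:extremal}
Suppose that $f$ is Bernoulli, and let $\mathcal C_n$ be partitions of $N$ with $\log\#\mathcal C_n=o(n)$. For each $n$ there is a pair of random points $(x,y)$ and $(x',y')$, each with law $\mu\times\nu$, such that $(x',y')$ is independent of the atom of $\mathcal C_n$ containing $y$, and
\[
\mathbb E\,\frac1n\sum_{i<n}d(y_i,y_i')\to0.
\]
\end{lemma}

\begin{proof}
Identify $f$ with the shift on an independent process $(\omega_i)$. Given $\delta>0$, choose $k$ and an $N$-valued function $F$ of $\omega_{-k},\dots,\omega_k$ with $\mathbb E\,d(y,F)\le\delta$. Let $L=n+2k$.

Marton's inequality \cite{Mar} states that $\bar d_L(Q,P)\le\sqrt{\mathrm{KL}(Q\|P)/(2L)}$ whenever $P$ is a product measure on words of length $L$. Apply it to the conditional law of $\omega_{-k},\dots,\omega_{n+k-1}$ given each atom of $\mathcal C_n$. The average relative entropy is at most $\log\#\mathcal C_n$. Extend the resulting couplings to the remaining coordinates, and average over the atoms.

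This gives a pair with the required marginals and independence. The expected proportion of disagreements among the $L$ coordinates is $o(1)$. So the expected mean distance is at most $2\delta+o(1)$. Finally, let $\delta\to0$ sufficiently slowly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:drift}]
Suppose that $f$ is Bernoulli. Choose $B_0$ so that the set
\[
M_0=\{x:|S_k(x)-k\bar\varphi|\le B_0k^{2/3}\text{ for all }k\ge1\}
\]
has measure greater than $0.99$. Let $\e>0$ be a small constant, to be fixed in Step 3. Constants below do not depend on $\e$ or $n$. Apply Lemma \ref{lem:extremal} to partitions into at most $Cn^6$ sets of diameter at most $n^{-2}$.

Let $I$ be the set of $0\le i<n$ such that $g^ix,g^ix'\in M_0$ and $y_i'=q_iy_i$ for some
\[
q_i=\begin{pmatrix}\alpha_i&\beta_i\\c_i&d_i\end{pmatrix}\in SL_2\R
\]
whose entries are within $\e$ of those of the identity. For large $n$, Markov's inequality gives $\#I\ge n/2$ with probability at least $1/2$. We work on this event.

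For $i,j\in I$, write $s=S_j-S_i$ and $s'=S_j'-S_i'$. Then
\begin{equation}\label{eq:conj}
h_{s'}q_ih_{-s}=\begin{pmatrix}\alpha_i+c_is'&\beta_i-\alpha_is+s'(d_i-c_is)\\c_i&d_i-c_is\end{pmatrix}.
\end{equation}
We say that $i\sim j$ if this matrix equals $q_j$. This is an equivalence relation, and $c_i$ is constant on each class.

\textit{Step 1: distinct classes are separated.} There is $\gamma_1>0$ such that, if $|c_i|,|c_j|\le\rho$ and $|i-j|\le\gamma_1/\rho$, then $i\sim j$.

Indeed, the matrix $p=q_j^{-1}h_{s'}q_ih_{-s}$ fixes $y_j$. By \eqref{eq:conj},
\[
\tr p=d_j(\alpha_i+c_is')-\beta_jc_i-c_j\big(\beta_i-\alpha_is+s'(d_i-c_is)\big)+\alpha_j(d_i-c_is).
\]
Since $\rho|s|$ and $\rho|s'|$ are at most $\gamma_1\|\varphi\|_\infty$, we have $\tr p=2+O(\e+\gamma_1)$. If $\e$ and $\gamma_1$ are small, then $p=\mathrm{id}$ by \eqref{eq:trace}.

\textit{Step 2: a class with lower left entry $c\ne0$ has at most $C|c|^{-3/4}$ elements.} Let $i<j$ lie in the class. By \eqref{eq:conj}, we have $d_j=d_i-cs$, so $|cs|\le2\e$. We also have $s'd_j=\alpha_is+O(\e)$. Since $\alpha_i=(1+\beta_ic)/d_i$, it follows that
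\[
d_id_js'=s+O(\e).
\]
Both $s$ and $s'$ equal $\bar\varphi\,(j-i)+O((j-i)^{2/3})$, because $g^ix,g^ix'\in M_0$. As $\bar\varphi\ne0$, we obtain
\[
|d_id_j-1|\le C(j-i)^{-1/3}.
\]

Suppose the class has at least $2L+1$ elements, with $L$ large. Choose $i<j<l$ in it with $j-i\ge L$ and $l-j\ge L$. Applying the last estimate to $(i,j)$ and to $(i,l)$ gives
\[
\tfrac12|c|\,|\bar\varphi|L\le|c|\,|S_l-S_j|=|d_j-d_l|\le CL^{-1/3}.
\]
Hence $L\le C|c|^{-3/4}$, as required.

\textit{Step 3: some $c_i$ is very small.} By Step 1, at most $n\rho/\gamma_1+1$ classes have $|c|\le\rho$. By Step 2, the number of $i\in I$ with $\rho/2<|c_i|\le\rho$ is therefore at most $C(n\rho+1)\rho^{-3/4}$. Sum this over the dyadic numbers $\rho\in[n^{-7/6},2\e]$. We find
\[
\#\{i\in I:|c_i|>n^{-7/6}\}\le C\big(n\e^{1/4}+n^{7/8}\big).
\]
Fix $\e$ so small that this is less than $n/2$ for large $n$. Then there is $i\in I$ with $|c_i|\le n^{-7/6}$.

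\textit{Step 4: this is unlikely.} Fix in advance a point in each atom of $\mathcal C_n$, and let $\hat y$ be the one in the atom containing $y$. Then $y=\hat q\hat y$, with $\hat q$ within $Cn^{-2}$ of the identity. For the index $i$ from Step 3,
\[
y'=h_{-S_i'}\,q_i\,h_{S_i}\,\hat q\,\hat y.
\]
Since $|S_i|,|S_i'|\le Cn$, the matrix acting on $\hat y$ belongs to the set
\[
\Omega_n=\left\{\begin{pmatrix}\alpha&\beta\\c&d\end{pmatrix}\in SL_2\R:\ |c|\le Cn^{-7/6},\ \tfrac12\le d\le2,\ |\beta|\le Cn\right\}.
\]
In these coordinates, Haar measure is a constant multiple of $|d|^{-1}$ times Lebesgue measure in $(\beta,c,d)$. So $\nu(\Omega_n\hat y)\le Cn^{-1/6}$. But $y'$ has law $\nu$ and is independent of $\hat y$. The event $y'\in\Omega_n\hat y$ thus has probability at most $Cn^{-1/6}$, whereas we have shown that it has probability at least $1/2$. This is a contradiction for large $n$.
\end{proof}

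\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\varphi$ is a coboundary, then $f$ is isomorphic to $g\times\mathrm{id}$, which is not ergodic. If $\int\varphi\,d\mu\ne0$, the law of the iterated logarithm for H\"older functions and Gibbs measures \cite{DP} verifies the hypothesis of Theorem \ref{thm:drift}, so $f$ is not Bernoulli. In the remaining case, $f$ is Bernoulli by Theorem \ref{thm:zero}.
\end{proof}

\end{document}
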